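\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\imag}{\mathbf{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\oO}{\mathcal{O}}

\title[Finite groups and Chern numbers of hyperk\"ahler manifolds]
{Finite symplectic automorphism groups and Chern numbers of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact irreducible hyperk\"ahler manifold of complex
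dimension $2n$. We prove that the order of every finite group of
symplectic automorphisms of $X$ is bounded by an explicit constant
depending only on $n$. We also prove that the Chern numbers of $X$ are at
most $(60n)^{3n}$ in absolute value, so that the hyperk\"ahler manifolds
of each dimension lie in finitely many complex cobordism classes. Nothing
is assumed on the deformation type or on the Betti numbers of $X$.

Both results come from localizing the Todd genus of $X$ at the fixed
locus of an automorphism. We show that the contribution of each fixed
component is nonnegative, and that it controls all the characteristic
numbers of the eigenbundles on that component. This is a consequence of a
general inequality for the Segre numbers of hyperholomorphic vector
bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
By a \emph{hyperk\"ahler manifold} we mean a compact, simply connected
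K\"ahler manifold $X$ such that $H^0(X,\Omega_X^2)$ is spanned by an
everywhere nondegenerate form $\sigma$. Its complex dimension is even,
say $2n$, and $\chi(X,\oO_X)=n+1$ (see \cite{Be1}). An automorphism $g$
of $X$ is \emph{symplectic} if $g^*\sigma=\sigma$.

A basic problem on these manifolds is to decide whether there are
finitely many deformation types in each dimension (see \cite{Be2}). In
this paper we consider two questions that would be answered by such a
finiteness theorem.
\begin{enumerate}
\item Is the order of a finite group of symplectic automorphisms of $X$
bounded in terms of $n$?
\item Are the Chern numbers of $X$, and in particular its Euler
characteristic, bounded in terms of $n$?
\end{enumerate}
We answer both in the affirmative, for all $n$ and with explicit
constants.

If $n=1$ then $X$ is a K3 surface. Nikulin \cite{Ni} proved that its
symplectic automorphisms of finite order have order at most $8$, and
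Mukai \cite{Muk} proved that its finite symplectic groups have order at
most $960$. If $n=2$ then Guan \cite{Gu} bounded the Betti numbers and
the Chern numbers of $X$, and Jiang and Liu \cite{JL} proved that
$\Aut(X)$ acts faithfully on $H^*(X;\QQ)$. Together with Minkowski's
bound for finite subgroups of $\GL(k,\QQ)$, this settles both questions
for $n=2$. There is also an extensive literature on symplectic
automorphisms of manifolds of the known deformation types, see e.g.
\cite{BNS,Ca,HM,Mo}.

For arbitrary manifolds of higher dimension, a number of inequalities
between characteristic numbers have been derived from Rozansky--Witten
theory, notably by Hitchin and Sawon \cite{HS} and by Jiang \cite{Ji}; see
\cite{BS,OSV,Sa} for further results and questions. The strongest
finiteness theorem that we know of is due to Engel, Filipazzi, Greer,
Mauri and Svaldi \cite{EFGMS}: hyperk\"ahler manifolds of a given
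dimension which admit a Lagrangian fibration belong to finitely many
deformation types. Combined with the hyperk\"ahler SYZ conjecture, this
gives finiteness for manifolds with $b_2\geq 5$. Even granting that
conjecture, this approach gives no explicit constants and does not cover
the cases $b_2=3,4$. Our arguments are independent of it.

\subsection{Finite subgroups of $\Aut(X)$}
Define
$$M(n)=\left\lfloor 2\pi\sqrt{n+1}\,(30n)^{3(n-1)/2}\right\rfloor,
\qquad C(n)=\lcm(1,2,\dots,M(n))^{30n^2}.$$
Our first main result answers question (1).

\begin{theorem}
\label{thm:groups}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$. The order of any
finite group of symplectic automorphisms of $X$ divides $C(n)$.
\end{theorem}

Most of the work goes into the case of cyclic groups, for which the bound
is much smaller.

\begin{theorem}
\label{thm:cyclic}
Let $g$ be a symplectic automorphism of finite order of a hyperk\"ahler
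manifold of dimension $2n$. Then the order of $g$ is the least common
multiple of $n$ natural numbers, none of which exceeds $M(n)$.
\end{theorem}

Note that $M(1)=\lfloor 2\pi\sqrt{2}\rfloor=8$, so for K3 surfaces this
is exactly Nikulin's bound. For larger $n$ we have not tried to optimize
the constants.

\begin{corollary}
\label{cor:Jordan}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$.
\begin{enumerate}
\item The kernel of $\Aut(X)\to\GL(H^2(X;\ZZ))$ has at most $C(n)$
elements.
\item Every finite subgroup of $\Aut(X)$ has a cyclic subgroup of index
at most $C(n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The kernel in (1) is finite by \cite[Proposition 9.1]{Hu}, and its
elements are symplectic. For (2), let $G\subset\Aut(X)$ be finite. The
action of $G$ on the line $\CC\sigma$ is given by a character
$G\to\CC^*$, whose image is cyclic and whose kernel has order at most
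$C(n)$. Any element mapping to a generator of the image generates a
subgroup of index at most $C(n)$.
\end{proof}

In the terminology of \cite{M}, statement (2) says that the automorphism
groups of all hyperk\"ahler manifolds of dimension $2n$ are
$(C(n),1)$-Jordan.

\subsection{Chern numbers}
Our second main result answers question (2).

\begin{theorem}
\label{thm:Chern}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$. If
$k_1+\dots+k_l=2n$, then
$$\left|\int_X c_{k_1}(X)\cdots c_{k_l}(X)\right|\leq (60n)^{3n}.$$
In particular, the hyperk\"ahler manifolds of dimension $2n$ represent
finitely many complex cobordism classes.
\end{theorem}

\begin{corollary}
\label{cor:even}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$ whose odd Betti
numbers vanish. Then $\sum_j b_j(X)\leq(60n)^{3n}$, and the orders of all
finite subgroups of $\Aut(X)$ are bounded in terms of $n$.
\end{corollary}

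\begin{proof}
The sum of the Betti numbers equals $\int_Xc_{2n}(X)$. If a finite group
acts on $\CC\sigma$ through a character of order $m$, then some element
has a primitive $m$-th root of unity as an eigenvalue on $H^2(X;\QQ)$.
Hence $\varphi(m)\leq b_2(X)$, where $\varphi$ is Euler's function. This
bounds $m$, and the group has order at most $mC(n)$.
\end{proof}

\begin{remark}
When $X$ has cohomology in odd degree we do not obtain a bound on the
individual Betti numbers, nor on the order of a non symplectic
automorphism.
\end{remark}

\subsection{Fixed points of symplectic automorphisms}
\label{ss:fixed}
For a complex vector bundle $E$ with Chern roots $x_1,\dots,x_r$ we define
the \emph{Segre classes} $s_j(E)$ by
$$\sum_{j\geq 0}s_j(E)t^j=\prod_{i=1}^r(1-tx_i)^{-1}.$$
They are polynomials with integer coefficients in the Chern classes of
$E$, and vice versa.

Let $g$ be a symplectic automorphism of finite order of $X$, possibly the
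identity, and let $F$ be a connected component of the fixed locus $X^g$.
The complex dimension of $F$ is even, and we denote it by $2d(F)$. The
bundle $TX|_F$ is the direct sum of the eigenbundles of $dg$. A
\emph{Segre number of $(F,g)$} is an integer of the form
$$\int_F s_{j_1}(E_1)\cdots s_{j_l}(E_l),\qquad j_1+\dots+j_l=2d(F),$$
where $E_1,\dots,E_l$ are eigenbundles, not necessarily distinct. Let
$S(F,g)$ be the maximum of the absolute values of these numbers, so that
$S(F,g)=1$ if $F$ is a point. Finally, let
$$\Delta(F,g)=\prod_{\lambda}|1-\lambda|,$$
where $\lambda$ runs over the eigenvalues of $dg$ on the normal bundle of
$F$, counted with multiplicity. The results above will be deduced from
the following one.

\begin{theorem}
\label{thm:fixed}
Let $g$ be a symplectic automorphism of finite order of a hyperk\"ahler
manifold $X$ of dimension $2n$. Then $S(F,g)\neq 0$ for at least one
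connected component $F$ of $X^g$, and
$$\sum_{F}\frac{S(F,g)}{(30n)^{3d(F)}\,\Delta(F,g)}\leq n+1,$$
where the sum runs over all connected components of $X^g$.
\end{theorem}

We have $\Delta(F,g)\leq 4^{n-d(F)}$, and $\chi(F,\oO_F)$ is a linear
combination of Segre numbers of $(F,g)$. So we obtain:

\begin{corollary}
In the situation of Theorem \ref{thm:fixed}, the automorphism $g$ has at
most $(n+1)4^n$ isolated fixed points, and at most $(n+1)(30n)^{3n}$
components $F$ of $X^g$ satisfy $\chi(F,\oO_F)\neq 0$.
\end{corollary}

The proof of Theorem \ref{thm:fixed} resembles the localization argument used
by Mundet i Riera \cite[Theorems 1.11 and 3.1]{M} to prove that groups of
Hamiltonian diffeomorphisms are Jordan, which has a precedent in Browder's
work \cite{Br}. In that argument a $p$-group acts on a manifold having a
Chern number which is not divisible by $p^k$. By inverting the
equivariant Euler class of the normal bundle, one finds a fixed locus on
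which some Chern number of the eigenbundles is again not divisible by
$p^k$. This gives fixed points for subgroups of bounded index.

Divisibility arguments of this kind, which have been developed further in
\cite{Ha1,Ha2,KZ}, bound the rank of a $p$-group. They cannot bound its
exponent, as the example of projective space shows. We also localize a
characteristic number, but we measure the local terms with the ordinary absolute value
instead of the $p$-adic one. The inverse of the Euler class in $K$-theory
contains the factor $\Delta(F,g)^{-1}$, which is large when some
eigenvalue is close to $1$. On projective space these large terms cancel
each other. The point of Theorem \ref{thm:fixed} is that on a
hyperk\"ahler manifold they cannot.

\subsection{Segre numbers of hyperholomorphic bundles}
The absence of cancellation comes from an inequality in which no group
appears. An \emph{almost hyperhermitian manifold} is a Riemannian manifold
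$F$ with two orthogonal almost complex structures $I,J$ satisfying
$IJ=-JI$. We orient it using $I$. A $2$-form $\alpha$ on $F$, possibly
with values in a vector bundle, is called \emph{invariant} if
$$\alpha(Iu,Iv)=\alpha(Ju,Jv)=\alpha(u,v)$$
for all tangent vectors $u,v$. Following Verbitsky \cite{V}, we call a
Hermitian vector bundle \emph{hyperholomorphic} if it has a unitary
connection with invariant curvature.

\begin{theorem}
\label{thm:Segre}
Let $F$ be a closed almost hyperhermitian manifold of real dimension
$4d$, and let $E_1,\dots,E_N$ be hyperholomorphic bundles over $F$, of
ranks between $1$ and $r$. For $t=(t_1,\dots,t_N)\in\RR^N$ let
$$f(t)=(-1)^d\int_F\prod_{a=1}^N\Big(\sum_{j\geq 0}s_j(E_a)t_a^j\Big).$$
Then $f(t)\geq 0$. Moreover, if $j_1+\dots+j_N=2d$, then
$$\left|\int_F\prod_{a=1}^N s_{j_a}(E_a)\,t_a^{j_a}\right|
\leq (81r)^d f(t).$$
\end{theorem}

It is essential for us that the constant does not depend on $N$. Indeed,
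the local term of the holomorphic Lefschetz formula is, up to the factor
$\Delta(F,g)^{-1}$, a limit of numbers of the form $f(t)$ with
$N\to\infty$.

The proof of Theorem \ref{thm:Segre} is pointwise. If $\alpha$ is a real
invariant $2$-form, then $(-1)^d\alpha^{2d}$ is a nonnegative multiple of
the volume form. The Chern--Weil integrand of $f(t)$ is an average of such
forms, with $\alpha$ depending quadratically on a Gaussian vector. So it
is the mean of a nonnegative polynomial, and the mean of a nonnegative
polynomial controls its coefficients.

Two of these ingredients are classical. The expression of Segre forms as
averages of powers of the curvature is familiar from the theory of
positive vector bundles, see e.g. \cite{Gul}. The infinite product which
we use for the Lefschetz integrand is the inverse Euler class in the loop
space approach to the index theorem of Atiyah and Witten \cite{At}, and
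its Gaussian interpretation underlies Bismut's probabilistic proof
\cite{Bi}. For K3 surfaces all fixed points are isolated, the local terms
are obviously positive, and the use of the Lefschetz formula is standard,
see \cite{Muk}.

\subsection{Contents}
Theorem \ref{thm:Segre} is proved in Section \ref{s:bundles}. In Section
\ref{s:localization} we combine it with the holomorphic Lefschetz formula
to prove Theorem \ref{thm:fixed}. Section \ref{s:p-groups} bounds the
order of a symplectic $p$-group in terms of its exponent. Theorems
\ref{thm:groups}, \ref{thm:cyclic} and \ref{thm:Chern} are proved in
Section \ref{s:proofs}.

\subsection{Conventions}
Dimensions of complex manifolds and ranks of complex vector bundles are
taken over $\CC$ unless we say otherwise. We write $\imag=\sqrt{-1}$. For
a tuple $j=(j_1,\dots,j_N)$ of nonnegative integers we set
$|j|=\sum_a j_a$. The expectation of a random variable $Q$ is denoted by
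$\EE[Q]$, and $\|Q\|_q=\EE[|Q|^q]^{1/q}$. Empty products are equal to $1$.

\section{Hyperholomorphic bundles}
\label{s:bundles}

\subsection{Invariant $2$-forms}

\begin{lemma}
\label{lemma:sign}
Let $V$ be a Euclidean vector space of real dimension $4d$, with
orthogonal complex structures $I,J$ such that $IJ=-JI$. Let $\vol$ be the
volume form for the orientation defined by $I$. If $\alpha$ is a real
invariant $2$-form on $V$, then $(-1)^d\alpha^{2d}$ is a nonnegative
multiple of $\vol$.
\end{lemma}

\begin{proof}
Since $\alpha$ is preserved by $I$, we can write
$\alpha(u,v)=\la IAu,v\ra$, where $A$ is symmetric and commutes with $I$.
Diagonalizing $A$ in a unitary basis of $(V,I)$ we get
$$\alpha^{2d}=(2d)!\,{\det}_{\CC}(A)\vol.$$
Since $\alpha$ is preserved by $J$, the map $IA$ commutes with $J$, so
$AJ=-JA$. Therefore $J$ exchanges the eigenspaces of $A$ with eigenvalues
$\mu$ and $-\mu$, and they have the same dimension. So either $A$ is
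singular, or its $2d$ eigenvalues on $(V,I)$ are
$\pm\mu_1,\dots,\pm\mu_d$. In both cases $(-1)^d\det_{\CC}(A)\geq 0$.
\end{proof}

\subsection{Gaussian vectors}
A \emph{standard Gaussian vector} in a Hermitian vector space of dimension
$r$ is a random vector $v$ with density $\pi^{-r}e^{-|v|^2}$. For an
$r\times r$ matrix $A$ define $s_j(A)$ by
$\sum_j s_j(A)t^j=\det(1-tA)^{-1}$.

\begin{lemma}
\label{lemma:Wick}
Let $v$ be a standard Gaussian vector in $\CC^r$, and let $A$ be an
$r\times r$ matrix with entries in a commutative $\CC$-algebra. Then
$$\EE\big[\la Av,v\ra^j\big]=j!\,s_j(A),\qquad\text{where }
\la Av,v\ra=\sum_{k,l}A_{kl}v_l\overline{v_k}.$$
\end{lemma}

\begin{proof}
Both sides are universal polynomials in the entries of $A$, so it suffices
to consider complex Hermitian matrices. By unitary invariance we may assume
that $A$ is diagonal, with entries $\mu_1,\dots,\mu_r$. The variables
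$|v_k|^2$ are independent and exponentially distributed with mean $1$.
Hence $\EE[e^{t\la Av,v\ra}]=\prod_k(1-t\mu_k)^{-1}$ for small $t$, and we
compare the coefficients of $t^j$.
\end{proof}

We will use the following standard consequence of Nelson's
hypercontractivity theorem (see \cite[Chapter 5]{Ja}). If $Q$ is a real
polynomial of degree at most $k$ in any finite number of independent real
Gaussian variables, then $\|Q\|_4\leq 3^{k/2}\|Q\|_2$. Since
$\|Q\|_2\leq\|Q\|_1^{1/3}\|Q\|_4^{2/3}$ by H\"older's inequality, it
follows that
\begin{equation}
\label{eq:hyper}
\|Q\|_2\leq 3^k\|Q\|_1.
\end{equation}

\begin{lemma}
\label{lemma:coefficients}
Let $v_1,\dots,v_N$ be independent standard Gaussian vectors in Hermitian
spaces of dimensions $r_1,\dots,r_N$, where $1\leq r_a\leq r$. Let
$$Q=\sum_{|j|=2d}Q_j,$$
where $Q_j$ is a real polynomial which is homogeneous of degree $2j_a$ in
the real coordinates of $v_a$, for every $a$. If $Q\geq 0$ everywhere,
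then for every $j$ we have
$$|\EE[Q_j]|\leq(81r)^d\,\EE[Q].$$
\end{lemma}

\begin{proof}
Let $\rho_a=|v_a|^2$. The variables $\rho_1,\dots,\rho_N$ and the
directions $v_1/|v_1|,\dots,v_N/|v_N|$ are all independent. The density of
$\rho_a$ is $\rho^{r_a-1}e^{-\rho}/(r_a-1)!$, so
$$\EE[\rho_a^k]=(r_a)_k:=r_a(r_a+1)\cdots(r_a+k-1).$$

Fix $j$. Let $\ell_a$ be the monic orthogonal polynomial of degree $j_a$
for the distribution of $\rho_a$, evaluated at $\rho_a$. It is a multiple
of a Laguerre polynomial, and it satisfies
$$\EE[\rho_a^k\ell_a]=0\quad\text{for }k<j_a,\qquad
\EE[\rho_a^{j_a}\ell_a]=\EE[\ell_a^2]=j_a!\,(r_a)_{j_a}.$$
Let $\ell=\prod_a\ell_a$. For any tuple $k$ with $|k|=2d$, the polynomial
$Q_k$ is the product of $\prod_a\rho_a^{k_a}$ and a function of the
directions. Hence
$$\EE[Q_k\ell]=\EE[Q_k]\prod_a
\frac{\EE[\rho_a^{k_a}\ell_a]}{\EE[\rho_a^{k_a}]}.$$
If $k\neq j$ then $k_a<j_a$ for some $a$, because $|k|=|j|$, and the right
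hand side vanishes. Consequently
$$\EE[Q\ell]=\EE[Q_j]\prod_a j_a!.$$
On the other hand, the inequality $(r_a)_{j_a}\leq j_a!\,r^{j_a}$ gives
$\|\ell\|_2\leq r^d\prod_a j_a!$. By the Cauchy--Schwarz inequality,
$$|\EE[Q_j]|\leq r^d\|Q\|_2.$$
Finally, $Q$ has degree at most $4d$ and is nonnegative, so
(\ref{eq:hyper}) gives $\|Q\|_2\leq 81^d\|Q\|_1=81^d\,\EE[Q]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Segre}}
Let $R_a$ be the invariant curvature of a unitary connection on $E_a$, and
let $\Omega_a=\frac{\imag}{2\pi}R_a$. This is an invariant $2$-form with
values in the Hermitian endomorphisms of $E_a$. By Chern--Weil theory, the
form $s_j(\Omega_a)$ represents $s_j(E_a)$.

Fix a point $y\in F$. For $v_a\in(E_a)_y$ the expression
$\la\Omega_av_a,v_a\ra$ is a real invariant $2$-form on $T_yF$. Define
polynomials $Q_j$ in $v_1,\dots,v_N$, for $|j|=2d$, by
$$Q_j\vol=(-1)^d\prod_a
\frac{t_a^{j_a}\la\Omega_av_a,v_a\ra^{j_a}}{j_a!}.$$
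Forms of even degree commute, so their sum $Q$ satisfies
$$Q\vol=\frac{(-1)^d}{(2d)!}
\Big(\sum_a t_a\la\Omega_av_a,v_a\ra\Big)^{2d}.$$
By Lemma \ref{lemma:sign} we have $Q\geq 0$.

Now let the $v_a$ be independent standard Gaussian vectors. By Lemma
\ref{lemma:Wick},
$$\EE[Q_j]\vol=(-1)^d\prod_a s_{j_a}(\Omega_a)\,t_a^{j_a}
\qquad\text{at }y.$$
Letting $y$ vary and summing over $j$, we get
$f(t)=\int_F\EE[Q]\vol\geq 0$. The second statement follows by integrating
over $F$ the inequality in Lemma \ref{lemma:coefficients}.
\qed

\section{Localization}
\label{s:localization}

In this section and in the next one, $X$ is a hyperk\"ahler manifold of
dimension $2n$, and $I$ denotes its complex structure.

\subsection{Invariant metrics}
The following lemma is well known.

\begin{lemma}
\label{lemma:metric}
Let $G$ be a finite group of symplectic automorphisms of $X$. There exist
a Riemannian metric on $X$ and complex structures $J,K$, all preserved by
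$G$, such that $I,J,K$ are orthogonal and parallel and $IJ=-JI=K$.
\end{lemma}

\begin{proof}
Averaging gives a $G$-invariant K\"ahler class. By Yau's theorem it
contains a unique Ricci flat K\"ahler metric, which is therefore
$G$-invariant. The form $\sigma$ is parallel for this metric. After
multiplying it by a positive constant, its real and imaginary parts are the
K\"ahler forms of complex structures $J$ and $K$ with the stated
properties (see \cite{Be1}). These are determined by the metric and by
$\sigma$, so $G$ preserves them.
\end{proof}

\subsection{The eigenbundles}
Let $g$ be a symplectic automorphism of $X$ of finite order, and apply
Lemma \ref{lemma:metric} to the group it generates. Let $F$ be a connected
component of $X^g$. Its tangent spaces are the fixed subspaces of $dg$, so
they are preserved by $I$ and $J$. Hence $F$ is a closed almost
hyperhermitian manifold, of real dimension $4d$ with $d=d(F)$.

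For $\theta\in[0,2\pi)$ let $E_\theta\subseteq(TX|_F,I)$ be the subbundle
on which $dg$ acts as multiplication by $e^{\imag\theta}$. Let $\Theta$ be
the set of those $\theta$ for which $E_\theta\neq 0$. We have
$$TX|_F=\bigoplus_{\theta\in\Theta}E_\theta,\qquad E_0=TF.$$

\begin{lemma}
\label{lemma:eigenbundles}
Each $E_\theta$ is hyperholomorphic, and
$$\Delta(F,g)=\prod_{\theta\in\Theta\setminus\{0\}}
(1-e^{-\imag\theta})^{\rk E_\theta}.$$
\end{lemma}

\begin{proof}
The metric on $X$ is K\"ahler with respect to both $I$ and $J$, so the
curvature $R$ of the Levi-Civita connection satisfies
$R(Iu,Iv)=R(Ju,Jv)=R(u,v)$. Since $g$ is an isometry fixing $F$ pointwise,
$dg$ commutes with parallel transport along paths in $F$. So $E_\theta$ is
a parallel subbundle of $TX|_F$. The curvature of the induced unitary
connection is the restriction of $R$, and hence is invariant.

Since $dg$ preserves $\sigma$, the bundles $E_\theta$ and
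$E_{2\pi-\theta}$ have the same rank for $0<\theta<2\pi$. So the factors
in the product with $\theta\neq\pi$ come in conjugate pairs, and the factor
with $\theta=\pi$ is positive. This proves the formula.
\end{proof}

\subsection{The local terms}
Define power series with constant term $1$ by
$$\phi_0(x)=\frac{x}{1-e^{-x}},\qquad
\phi_\theta(x)=\frac{1-e^{-\imag\theta}}{1-e^{-\imag\theta-x}}
\quad\text{for }0<\theta<2\pi.$$
Let
$$u(F)=\int_F\prod_{\theta\in\Theta}\prod_{x}\phi_\theta(x),$$
where in the inner product $x$ runs over the Chern roots of $E_\theta$.

The algebra $H^*(X,\oO_X)$ has basis
$1,\overline{\sigma},\dots,\overline{\sigma}^n$ (see \cite{Be1}), so it is
concentrated in even degrees and $g$ acts trivially on it. In view of Lemma
\ref{lemma:eigenbundles}, the holomorphic Lefschetz formula
\cite[Theorem 4.6]{AS} for the sheaf $\oO_X$ reads
\begin{equation}
\label{eq:Lefschetz}
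\sum_F\frac{u(F)}{\Delta(F,g)}=n+1.
\end{equation}

For a natural number $L$ consider the finite set
$$\mathcal{A}_L=\{(\theta,k)\in\Theta\times\ZZ\mid |k|\leq L,\
(\theta,k)\neq(0,0)\}.$$
For $a=(\theta,k)\in\mathcal{A}_L$ let $E_a=E_\theta$ and
$t_a=(\theta+2\pi k)^{-1}$. Define
$$f_L=(-1)^d\int_F\prod_{a\in\mathcal{A}_L}
\Big(\sum_{j\geq0}s_j(E_a)t_a^j\Big).$$

\begin{lemma}
\label{lemma:product}
We have $u(F)=\lim_{L\to\infty}f_L$.
\end{lemma}

\begin{proof}
Euler's product formula for the sine gives
$$\frac{\sin\pi z}{\pi z}=\lim_{L\to\infty}\prod_{0<|k|\leq L}
\Big(1+\frac{z}{k}\Big),\qquad
\frac{\sin\pi(z+b)}{\sin\pi b}=\lim_{L\to\infty}\prod_{|k|\leq L}
\Big(1+\frac{z}{b+k}\Big)$$
for $0<b<1$, locally uniformly in $z$. Setting $z=x/(2\pi\imag)$ and
$b=\theta/(2\pi)$ we obtain, for every $\theta\in[0,2\pi)$,
$$\phi_\theta(x)=e^{x/2}\lim_{L\to\infty}
\prod_{\substack{|k|\leq L\\ \theta+2\pi k\neq 0}}
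\Big(1-\frac{\imag x}{\theta+2\pi k}\Big)^{-1}.$$
The convergence is uniform near $x=0$, so each Taylor coefficient
converges. The product of the factors $e^{x/2}$ over all the Chern roots of
$TX|_F$ is $1$, because $c_1(X)=0$. Hence
$$u(F)=\lim_{L\to\infty}\int_F\prod_{a\in\mathcal{A}_L}
\Big(\sum_{j\geq 0}s_j(E_a)(\imag t_a)^j\Big).$$
Only the terms of total degree $2d$ in the $t_a$ contribute to the
integral, and $\imag^{2d}=(-1)^d$.
\end{proof}

\begin{lemma}
\label{lemma:local}
The number $u(F)$ is real, and $S(F,g)\leq(30n)^{3d}u(F)$. If $S(F,g)=0$
then $u(F)=0$.
\end{lemma}

\begin{proof}
Each $f_L$ is a real linear combination of Segre numbers of $(F,g)$. By
Lemma \ref{lemma:product}, $u(F)$ is real, and it vanishes if $S(F,g)$
does.

If $d=0$ then $u(F)=S(F,g)=1$. Suppose that $d\geq 1$, and consider a Segre
number
$$s=\int_Fs_{j_1}(E_{\theta_1})\cdots s_{j_l}(E_{\theta_l}).$$
We may assume that all $j_i$ are positive, so $l\leq 2d$. If $L\geq 2d$,
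then the pairs $a_i=(\theta_i,-i)$, for $1\leq i\leq l$, are distinct
elements of $\mathcal{A}_L$, and
$$|t_{a_i}|=\frac{1}{2\pi i-\theta_i}\geq\frac{1}{4\pi d}.$$
By Lemma \ref{lemma:eigenbundles} we can apply Theorem \ref{thm:Segre} to
the bundles $(E_a)_{a\in\mathcal{A}_L}$, with $r=2n$. We give the index
$a_i$ the exponent $j_i$, and all other indices the exponent $0$. The
result is
$$|s|\leq(4\pi d)^{2d}(162n)^d f_L\leq(30n)^{3d}f_L,$$
where we have used $d\leq n$ and $16\pi^2\cdot 162<30^3$. Now let
$L\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fixed}}
By (\ref{eq:Lefschetz}) there is a component $F$ with $u(F)\neq 0$, and
Lemma \ref{lemma:local} implies that $S(F,g)\neq 0$ for this component. The
inequality in the theorem follows by substituting
$u(F)\geq(30n)^{-3d(F)}S(F,g)$ in each term of (\ref{eq:Lefschetz}).
\qed

\section{Finite $p$-groups}
\label{s:p-groups}

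Let $p$ be a prime, and let $\nu_p$ be the $p$-adic valuation. The
divisibility form of the localization argument enters our proof through the
following result of Koll\'ar and Zhuang \cite[\S 3]{KZ}, which builds on
\cite{Ha1}. We use it in place of \cite[Theorem 1.11]{M} because its bound
does not involve the Betti numbers.

\begin{theorem}[Koll\'ar--Zhuang]
\label{thm:KZ}
Let $A$ be a finite abelian $p$-group acting faithfully on a smooth
connected complex projective variety $Y$. Then the minimal number of
generators of $A$ is at most
$$\nu_p(\chi(Y,\oO_Y))+\frac{p}{p-1}\dim Y.$$
\end{theorem}

\begin{lemma}
\label{lemma:rank}
Any finite abelian $p$-group $A$ of symplectic automorphisms of $X$ can be
generated by $5n$ elements.
\end{lemma}

\begin{proof}
We reduce to the projective case by a standard twistor argument. Take a
metric and complex structures $I,J,K$ as in Lemma \ref{lemma:metric}, with
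K\"ahler classes $\omega_I,\omega_J,\omega_K$. For every unit vector
$(a,b,c)\in\RR^3$, the complex structure $I'=aI+bJ+cK$ is preserved by $A$,
and $(X,I')$ is a hyperk\"ahler manifold.

We recall some facts from \cite{Hu}. The Beauville--Bogomolov form $q$ on
$H^2(X;\RR)$ is the same for all these structures. It is positive definite
on the span $\Pi$ of $\omega_I,\omega_J,\omega_K$ and negative definite on
$\Pi^\perp$. A real class has type $(1,1)$ for $I'$ if and only if its
orthogonal projection to $\Pi$ is a multiple of
$a\omega_I+b\omega_J+c\omega_K$. Finally, by Huybrechts's projectivity
criterion (\cite[Theorem 3.11]{Hu} and its erratum), a hyperk\"ahler
manifold is projective if it has an integral class $h$ of type $(1,1)$ with
$q(h)>0$.

Choose any integral class $h$ with $q(h)>0$. Its projection to $\Pi$ is
nonzero, so $h$ has type $(1,1)$ for a suitable $I'$. Then $(X,I')$ is
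projective, and $A$ acts faithfully on it. By Theorem \ref{thm:KZ}, the
group $A$ needs at most $\log_2(n+1)+4n\leq 5n$ generators.
\end{proof}

The next lemma is proved in the same way as \cite[Lemma 4.3]{M}.

\begin{lemma}
\label{lemma:exponent}
Let $P$ be a finite $p$-group of symplectic automorphisms of $X$, of
exponent $p^e$. Then $|P|$ divides $p^{30n^2e}$.
\end{lemma}

\begin{proof}
Let $B$ be a maximal abelian normal subgroup of $P$. Such a subgroup of a
finite $p$-group is its own centralizer, so $P/B$ embeds in $\Aut(B)$. By
Lemma \ref{lemma:rank}, $B$ can be generated by $5n$ elements. Hence
$|B|\leq p^{5ne}$ and $|\Aut(B)|\leq|B|^{5n}$. It follows that
$|P|\leq p^{5n(5n+1)e}\leq p^{30n^2e}$, and both sides are powers of $p$.
\end{proof}

\section{Proofs of the main theorems}
\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:cyclic}}
By Theorem \ref{thm:fixed} there is a component $F$ of $X^g$ with
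$S(F,g)\neq 0$. Segre numbers are integers, so $S(F,g)\geq 1$. Let
$d=d(F)$.

If $g'$ is any generator of the group $\la g\ra$, then $g$ and $g'$ have
the same fixed locus and the same eigenbundles. Hence
$S(F,g')=S(F,g)\geq1$. We apply Theorem \ref{thm:fixed} to $g'$ and keep
only the term corresponding to $F$, which is allowed because all terms are
nonnegative. This gives
\begin{equation}
\label{eq:Delta}
\Delta(F,g')\geq\frac{1}{(n+1)(30n)^{3d}}
\qquad\text{for every generator $g'$ of $\la g\ra$.}
\end{equation}

Let $y\in F$. We claim that every eigenvalue $\lambda$ of $dg$ on $T_yX$
has order $m\leq M(n)$. Since $M(n)\geq 8$, we may assume that $m\geq 3$.
Then $\lambda$ and $\lambda^{-1}$ are distinct eigenvalues on the normal
space of $F$, and in particular $d\leq n-1$. The units modulo the order of
$g$ surject onto the units modulo $m$. So we can choose a generator $g'$
which acts on the corresponding eigenspaces by $e^{2\pi\imag/m}$ and
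$e^{-2\pi\imag/m}$. Each of the remaining $2(n-d-1)$ factors of
$\Delta(F,g')$ is at most $2$, so
$$\Delta(F,g')\leq\Big(\frac{2\pi}{m}\Big)^2 4^{n-d-1}.$$
Comparing with (\ref{eq:Delta}) we find
$$m^2\leq 4\pi^2(n+1)\,4^{n-d-1}(30n)^{3d}
\leq 4\pi^2(n+1)(30n)^{3(n-1)},$$
which proves the claim.

An isometry of a connected manifold which fixes $y$ is determined by its
differential at $y$. So the order of $g$ is the least common multiple of
the orders of the eigenvalues of $dg$ on $T_yX$. Since $dg$ is symplectic,
these eigenvalues form $n$ pairs $\lambda,\lambda^{-1}$, and the theorem
follows.
\qed

\subsection{Proof of Theorem \ref{thm:groups}}
Let $G$ be a finite group of symplectic automorphisms of $X$, and let $P$
be a Sylow $p$-subgroup of $G$, of exponent $p^e$. Then $P$ has an element
of order $p^e$. If a prime power is the least common multiple of some
natural numbers then it is equal to one of them, so Theorem
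\ref{thm:cyclic} gives $p^e\leq M(n)$. Hence $p^e$ divides
$\lcm(1,\dots,M(n))$, and by Lemma \ref{lemma:exponent} the order of $P$
divides $C(n)$. This holds for every prime $p$, so $|G|$ divides $C(n)$.
\qed

\subsection{Proof of Theorem \ref{thm:Chern}}
Apply Theorem \ref{thm:fixed} to the identity of $X$. The only fixed
component is $X$, the only eigenbundle is $TX$, and $\Delta=1$. So whenever
$j_1+\dots+j_l=2n$ we have
$$\left|\int_Xs_{j_1}(TX)\cdots s_{j_l}(TX)\right|\leq(n+1)(30n)^{3n}.$$
The series $\sum_k(-1)^kc_k(X)t^k$ is the inverse of $\sum_js_j(TX)t^j$.
Hence, for $k\geq1$, the class $c_k(X)$ is a signed sum of $2^{k-1}$
monomials in the Segre classes, one for each ordered partition of $k$. A
Chern number of $X$ is therefore a signed sum of at most $4^n$ Segre
numbers, and its absolute value is at most
$$4^n(n+1)(30n)^{3n}\leq 8^n(30n)^{3n}=(60n)^{3n}.$$
The last statement of the theorem follows because, by the theorem of Milnor
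and Novikov, a complex cobordism class is determined by its Chern numbers.
\qed

\end{document}
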